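# Sharp spin waves in the undoped and lightly doped t-J model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dynamical spin correlation function of the square-lattice $t$-$J$ model near $(\pi,\pi)$ in the thermodynamic limit. For the undoped spin-1/2 Néel state in zero field we prove that, as the distance $k$ from $(\pi,\pi)$ tends to zero, one line of vanishing relative width carries all the transverse weight. Its frequency is of order $|k|$, and its weight is a constant divided by its frequency. The same line appears for every $t/J$ in the limit of small hole concentration $\delta$, provided a staggered field that vanishes more slowly than $\delta$ orients the order. The proof rests on the Lee-Yang theorem and uses no expansion in $1/S$ or $t/J$.

PACS numbers: 75.10.Jm, 75.30.Ds, 75.50.Ee

Magnetic excitations survive in the cuprates far beyond the doping at which Néel order is lost [1]. They can be read as particle-hole pairs of a nested Fermi surface, or as descendants of the spin waves of the insulator. Eder and Ohta [2] found that the second reading applies to $t$-$J$ clusters of up to 20 sites. Assuming a macroscopic staggered moment, they also built a trial state with energy of order one, and they expected the mode to survive in the infinite system. Their single-pole formula, however, comes from keeping only two states.

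Rigorous work has bounded energies but not line shapes. Long-range order implies states at $(\pi,\pi)$ whose energy vanishes as the inverse volume [3,4]. Sum rules bound the excitation energy from above [5]. For the undoped model, Koma [6] constructed wave packets whose mean energy lies between two multiples of their momentum. These results allow a broad continuum or several branches. Spin-wave theory and hydrodynamics [7] predict a single sharp branch, and this is what we prove.

The model is

$$
H=-t\sum_{\langle ij\rangle\sigma}(\hat c^\dagger_{i\sigma}\hat c_{j\sigma}+{\rm H.c.})+J\sum_{\langle ij\rangle}\Big(\mathbf S_i\cdot\mathbf S_j-\frac{n_in_j}4\Big)-h\sum_iN_i^z , \tag{1}
$$

where $J>0$, double occupancy is excluded, and $\mathbf N_i=2(-1)^i\mathbf S_i$. A ground state of the infinite lattice means a state of period two that minimizes the energy per site at given $\delta$. Densities and structure factors are averaged over the unit cell. The letters $C,c$ denote positive constants.

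Let $m$ be the largest value of $\langle N^z\rangle$ among ground states with $\delta=h=0$. Chadha *et al.* [8] gave a computer-assisted proof of long-range order in this case, so $m>0$ by Ref. [4]. Also $m<1$, since the classical Néel state is not a ground state. The *Néel state* $\langle\cdot\rangle$ is a limit of the undoped ground states on even $L\times L$ tori, with $L\to\infty$ and then $h\downarrow0$ along subsequences. It has $\langle N_i^z\rangle=m$.

The transverse spin correlation function at momentum $(\pi,\pi)+k$ is defined by

$$
\langle N^x_j(t')N^x_0\rangle=\int\frac{d^2k}{(2\pi)^2}\int e^{ik\cdot j-i\omega t'}S(k,d\omega), \tag{2}
$$

and $S(k)$ denotes its total weight.

**Theorem.** *In the Néel state there are constants $A,v_1,v_2>0$ such that, with $\omega_k=A/(2S(k))$, the following hold.*

*(i) For every $\epsilon>0$,*

$$
\lim_{k\to0}\frac{S\big(k,\{|\omega-\omega_k|<\epsilon\omega_k\}\big)}{S(k)}=1. \tag{3}
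$$

*(ii) For small $k$ the velocity $v(k)=\omega_k/|k|$ lies in $[v_1,v_2]$. Moreover $v(k)/v(k')\to1$ when $k,k'\to0$ with $|k|/|k'|$ bounded above and below.*

*(iii) Fix any $t$. Take ground states of (1) with $\delta\to0$ and $h\to0$, and assume either $\delta/h\to0$ or $\langle N^z\rangle\to m$. Then their measures $S(k,d\omega)d^2k$ converge weakly to that of the Néel state. In particular, the fraction of their weight in the disc $|k-k_0|<|k_0|/2$ that has $|\omega-\omega_k|<\epsilon\omega_k$ tends to one as $\delta\to0$ and then $k_0\to0$.*

The scheme is as follows. We show that slowly varying sources can turn the ordered moment but, to second order, cannot change its length. This gives a closed equation for the transverse response. Positivity and the finite speed of propagation then leave only a single pole. The holes are added at the end.

We begin with the sum rules of the undoped model. Let $\mu_k$ be the even measure that equals $\omega S(k,d\omega)$ for $\omega>0$. On a torus,

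$$
\int e^{-i\omega t'}\mu_k(d\omega)=\sum_je^{-ik\cdot j}\big\langle[[N_j^x(t'),H],N_0^x]\big\rangle . \tag{4}
$$

By the Lieb-Robinson bound [9] the summand is at most $Ce^{V|t'|-|j|}$. Hence (4) also defines $\mu_k$ in the Néel state, continuously in $k$, including $k=0$. The $f$-sum rule and the infrared bound [10], which remains valid in a staggered field [6], give

$$
\mu_k(\mathbb R)\le C,\qquad \int\omega^{-2}\mu_k(d\omega)\le C/k^2 . \tag{5}
$$

Thus $S(k,d\omega)=\mu_k(d\omega)/\omega$, $\omega>0$, is defined for every $k\ne0$, and $S(k)\le C/|k|$.

We put $A=\mu_0(\{0\})$ and check that it is positive. On a torus with $h>0$, rotating the field gives $\int\omega^{-2}d\mu_0=\langle N^z\rangle/h$. Since $[H,\sum S^y_i]=ih\sum N_i^x$, the infrared bound on the uniform susceptibility reads $\int\omega^{-4}d\mu_0\le C/h^2$. For fixed $\omega_0$ and small $h$, the Schwarz inequality gives

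$$
\big(\langle N^z\rangle/h-C/\omega_0^2\big)^2\le \mu_0([-\omega_0,\omega_0])\,C/h^2 .
$$

So $A\ge m^2/C$. The same sum rules give $S(0)\le C/\sqrt h$, so the momentum $k=0$ contributes nothing to (2) as $L\to\infty$.

Let $a,b$ denote points of the lattice times imaginary time, and let $\int_b$ include the lattice sum. Put $G(a,b)=\langle{\rm T}N^x(a)N^x(b)\rangle$ and $(Gf)(a)=\int_bG(a,b)f(b)$. Marshall's sign rule gives $G\ge0$, also in any nonnegative longitudinal source. By (5),

$$
\hat G(k,\nu)=\int\frac{\mu_k(d\omega)}{\omega^2+\nu^2}\le\frac C{k^2+\nu^2}.
$$

We majorize indicator functions by band-limited ones. For a space-time cube of side $\ell$ and an equal-time square of side $R$, this yields

$$
\sup_a\int_{b\in\rm cube}G(a,b)\le C\ell^2,\qquad \sup_a\sum_{b\in\rm square}G(a,b)\le CR. \tag{6}
$$

Next we take a scaling limit. Let $\chi$ be a Schwartz function whose Fourier transform is supported in $[-T,T]$. By (4), $\int\chi(\ell\omega)\mu_{k/\ell}(d\omega)$ differs by $o(1)$, uniformly in $k$, from a function of $k$ whose spectrum lies in the disc of radius $2VT$. It is bounded by $C\sup|\chi|$. Bernstein's inequality therefore bounds the gradient of that function by $CT\sup|\chi|+o(1)$.

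Consequently every sequence $\ell\to\infty$ has a subsequence along which the rescaled measures converge vaguely, locally uniformly in $k$. The limits $\mu_k^\infty$ satisfy

$$
\Big|\int\chi\,d\mu_k^\infty-A\chi(0)\Big|\le CT|k|\sup|\chi| .
$$

Taking $\chi(\epsilon\omega)$ with $\epsilon\to0$ shows that every $\mu_k^\infty$ has mass $A$. Taking $\cos(t'\omega)\chi(\epsilon\omega)$ shows that

$$
k\mapsto\int\cos(t'\omega)\,d\mu_k^\infty\quad\text{has spectrum in the disc of radius }2V|t'|. \tag{7}
$$

For $\nu\neq0$, the function $\ell^{-2}\hat G(k/\ell,\nu/\ell)$ tends to

$$
K(k,\nu)=\int\frac{d\mu_k^\infty}{\omega^2+\nu^2}\le\frac C{k^2+\nu^2},\qquad K(0,\nu)=\frac A{\nu^2}. \tag{8}
$$

It remains to show that $K$ has a single pole.

For this purpose we introduce bounded, compactly supported complex sources $w(a)\in\mathbb C^3$. Define

$$
Z[w]=\big\langle{\rm T}e^{\int w\cdot\mathbf N}\big\rangle,\qquad \langle O\rangle_w=\big\langle{\rm T}\,O\,e^{\int w\cdot\mathbf N}\big\rangle/Z[w],\qquad g_a[w]=\langle\mathbf N(a)\rangle_w .
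$$

The time axis may contain finitely many *pulses*, which are extra unit intervals during which $H$ is switched off. A constant source on a pulse inserts the operator $e^{w\cdot\mathbf N}$.

For a real unit vector $e$ let $\mathcal T_e=\{w:{\rm Re}\,w\cdot e\ge|{\rm Im}\,w\times e|\}$. Call an operator stable if none of its matrix elements vanishes between product states with all $\mathbf N_i$ in the open hemisphere around $e$. The bond factors $e^{-\tau\mathbf S_i\cdot\mathbf S_j}$ are stable [11]. So is $e^{w\cdot\mathbf N_i}$ for $w\in\mathcal T_e$, because the flow it generates on the Bloch sphere never crosses the equator outward. By Asano's contraction lemma [11], the trace of a product of such factors is nonzero once a small field along $e$ is added throughout. Trotter's formula and Hurwitz's theorem then give the Lee-Yang theorem in the following form, for every $e$ with $e_z\ge0$.

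**(LY)** *If $\mathcal T_e$-valued sources depend holomorphically on parameters in a connected domain, then $Z$ vanishes nowhere in that domain or everywhere.*

Let $\xi=e+ie'$, with $e'$ a real unit vector perpendicular to $e$. For ${\rm Re}\,\zeta>0$ we have $\zeta\xi\in\mathcal T_e$ and $e^{\zeta\xi\cdot\mathbf N}=1+\zeta\xi\cdot\mathbf N$. Inserting this factor and using (LY) gives ${\rm Re}\,\xi\cdot g_a\ge0$. In other words,

$$
w\text{ is }\mathcal T_e\text{-valued and }Z[w]\ne0\quad\Longrightarrow\quad g_a[w]\in\mathcal T_e . \tag{9}
$$

The tubes $\mathcal T_{\pm\hat x}$ meet in the *edge*, where $w^x$ is imaginary and $w^y,w^z$ are real. For edge sources $Z$ is real and $g_a$ lies in the edge. This is seen in a basis in which $S^y$ and $S^z$ are real.

We now establish three estimates. The first says that $G$ controls the response of every local observable. It also holds at finite $L$, $h$ and temperature.

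**(A)** *Let $O$ be a product of spin components at distinct equal-time points $a_1,\dots,a_p$. Suppose that ${\rm Re}\,w^x-|{\rm Im}\,w\times\hat x|\ge\kappa|w|$ everywhere, with $\kappa>0$, and that $\varepsilon=\sum_j(G|w|)(a_j)\le1$. Then $Z[w]\neq0$ and $|\langle O\rangle_w-\langle O\rangle|\le C_{p,\kappa}\,\varepsilon$.*

Consider the sources $\lambda|w|\hat x+\lambda'w$. They lie in $\mathcal T_{\hat x}$ for ${\rm Re}\,\lambda>0$, $\lambda'=0$. They also do so on the cone over the complex $\kappa/4$-neighbourhood of the segment from $(1,0)$ to $(0,1)$. Both sets reach the origin, so $Z\neq0$ on them. For these sources put

$$
q(\zeta)=\Big\langle\prod_j\big(1+i\zeta c_j\,\xi_j\cdot\mathbf N(a_j)\big)\Big\rangle=\prod_l(1+\zeta\rho_l),
$$

where $\xi_j\in\{\hat x\pm i\hat y,\hat x\pm i\hat z\}$ and the $c_j\ge0$ are small. By (LY), ${\rm Im}\,\rho_l\ge0$ and $q(1)\ne0$. Thus $\Phi=\sum_l\ln(1+\rho_l)$ is holomorphic in the parameters, with ${\rm Im}\,\Phi\ge0$.

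At zero source $q$ is a real polynomial, so the $\rho_l$ are real and small. For $\lambda'=0$ and $\lambda\downarrow0$, (9) gives

$$
{\rm Im}\,\Phi\le2\sum_l{\rm Im}\,\rho_l=2\sum_jc_j\,{\rm Re}\,\xi_j\cdot g_{a_j}\le4\sum_j{\rm Re}\,g^x_{a_j}=4\lambda\varepsilon+o(\lambda).
$$

So $\Psi=-i(\Phi-\Phi(0))$ has nonnegative real part, vanishes at the origin, and has $\lambda$-derivative at most $4\varepsilon$ there. Julia's lemma gives $|\Psi(1,0)|\le4\varepsilon$. Harnack's inequality along the segment gives $|\Psi(0,1)|\le C_\kappa\varepsilon$. Since $q(1)$ is multi-affine in the $c_j$ and the vectors $\xi$ span $\mathbb C^3$, (A) follows.

The second estimate is what allows us to work in zero field. Known Lee-Yang gap bounds [12] are proportional to $h$. Here the order itself keeps the zeros away.

**(B)** *In the Néel state there is $\varepsilon_0>0$ such that every complex source with $\sup_a(G|w|)(a)\le\varepsilon_0$ has $Z[w]\ne0$ and $\sup_a|g_a[w]|\le C$.*

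On the edge write $w=(iw_1,w_2,w_3)$ and $g=(ig_1,g_2,g_3)$, so that

$$
d\ln Z=\int(-g_1dw_1+g_2dw_2+g_3dw_3).
$$

Let $\mathcal C$ be the cone $w_1\ge(w_2^2+w_3^2)^{1/2}$. Take an edge source with $Z\ne0$ and vary it in a $\mathcal C$-valued direction $\dot w$. As $-i\dot w\in\mathcal T_{\hat x}$, (9) shows that $\dot g_a\in\mathcal C$. An inequality of this kind for static susceptibilities appears in Ref. [13]. We need a strict version.

Inserting an operator $O$ at $a$ multiplies $Z$ by $\frac12{\rm Tr}\,O\Gamma$, where $\Gamma=1+g_a\cdot\mathbf N$. Let $\Gamma_0$ be the value of $\Gamma$ before the variation. If $g_a$ is near $m\hat z$, then $\Gamma_0$ is a multiple of the exponential of an edge source. We may therefore insert $\Gamma_0^{-1}$ as a pulse at $a$. The moment $\tilde g$ in the middle of this pulse is given by

$$
\Gamma_0^{-1/2}\,\Gamma\,\Gamma_0^{-1/2}\propto1+\tilde g\cdot\mathbf N,
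$$

and its variation also lies in $\mathcal C$. At $g_a=m\hat z$, the first and third components of that variation are $\dot g_1/\sqrt{1-m^2}$ and $\dot g_3/(1-m^2)$. By continuity there are $\gamma,\eta>0$ such that

$$
\dot g_1\ge\max\{|\dot g_2|,(1+2\gamma)|\dot g_3|\}\qquad\text{wherever }|g_a-m\hat z|\le\eta . \tag{10}
$$

Write $w\preceq w'$ if $d=w'-w$ satisfies $d_1\ge|d_2|+|d_3|/(1+2\gamma)$ everywhere. By (10), the mixed second derivative of $\ln Z$ in the directions $d$ and $\dot w$ is nonpositive. Now concentrate $\dot w$ at a point. It follows that $g_1\pm g_2$ and $g_1\pm g_3$ are nondecreasing for $\preceq$ at every point. This holds on any convex set of edge sources where $Z\ne0$ and $\sup_a|g_a-m\hat z|\le\eta$.

Given $f\ge0$, put $P_\pm=(\pm i,0,1+\gamma)f$ and $I=\{w:P_-\preceq w\preceq P_+\}$. The convex set $I$ contains all edge sources with $|w|\le c'f$, for some $c'>0$. The gain from (10) is that $(\pm i,0,1+\gamma)$ are interior points of the other tube $\mathcal T_{\hat z}$.

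By (9), the functions $\zeta\mapsto g_a[\zeta f]$ form a normal family in the interior of $\mathcal T_{\hat z}$. As $\sup Gf\to0$, they tend to $m\hat z$ in the interior of $\mathcal T_{\hat z}\cap\mathcal T_{\hat x}$ by (A). By Vitali's theorem they do so throughout. Hence, if $\sup Gf$ is below a fixed constant,

$$
|g_a[sP_\pm]-m\hat z|\le\eta/10\qquad\text{for all }a\text{ and }0\le s\le1.
$$

Let $s$ increase from $0$ to $1$. As long as $Z\ne0$ and $|g_a-m\hat z|\le\eta$ on $sI$, monotonicity improves the last bound to $\eta/2$. It also gives $|\ln Z|\le C\int f$. Both $Z$ and $Zg_a$ are continuous in the source, uniformly in $a$. So the bounds persist up to $s=1$.

We pass to complex sources by an edge-of-the-wedge argument. Let $w^0$ be an edge source and let $w^1,w^2$ be $\mathcal C$-valued, each bounded by $c'f/3$. Let $F(\zeta_1,\zeta_2)$ be one of the four monotone functions, continued analytically to $w^0+\zeta_1w^1+\zeta_2w^2$.

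For $y\in[0,1]^2$, the function $\lambda\mapsto F(\lambda y)$ is a Pick function by (9), and it is real and bounded on $[-1,1]$. It therefore equals $F(0)+\int_{-1}^1\lambda(1-\lambda x)^{-1}d\rho(x)$, with $\rho$ positive and of bounded mass. The degree-$n$ Taylor term of $F$ is thus bounded by $C$ on $[0,1]^2$, and hence by $C^{n+1}$ on the unit bidisc. So $g_a$ is holomorphic and bounded on a bidisc of fixed radius. Then $\ln Z$, whose derivatives are integrals of $g_a$, is holomorphic there too. These bidiscs cover all complex $w$ with $|w|\le c''f$. Choosing $f=|w|/c''$ proves (B).

Cauchy's estimates give two consequences when $\sup G|w|\le\varepsilon_0/2$. Adding pulses of strength $c/p$ at $p$ points shows that $p$-point functions in the presence of $w$ are bounded by $C_p$. Adding a pulse of strength $c/R$ on an $R\times R$ block, which (6) permits, changes $\ln Z$ by at most $CR$. So the averages $\bar{\mathbf N}_{\rm e},\bar{\mathbf N}_{\rm o}$ over the even and odd sites of the block satisfy

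$$
\big|\langle\bar N^\alpha_{\rm e}\bar N^\alpha_{\rm o}\rangle_w-\langle\bar N^\alpha_{\rm e}\rangle_w\langle\bar N^\alpha_{\rm o}\rangle_w\big|\le C/R. \tag{11}
$$

We turn to slowly varying sources. Let $u\ge0$ be continuous on $\mathbb R^3$ and positive exactly on an open cube. Let $\varphi$ be real and continuous, with compact support in that cube. Take

$$
w(a)=\ell^{-2}\big[r\,\varphi(a/\ell)\,\hat x+s\,u(a/\ell)\,\hat z\big]. \tag{12}
$$

By (6), (B) applies for small complex $r,s$, uniformly in $\ell$. Translating $a$ is the same as translating $w$. By Cauchy's estimate, $g_a$ is therefore equicontinuous in $X=a/\ell$ on the even sublattice. Along a further subsequence it converges to a function $g(X;r,s)$, holomorphic in $r$ and $s$. A unit translation combined with a rotation by $\pi$ about $\hat y$ shows that the limit on the odd sublattice is $(g^x,-g^y,g^z)$.

**(C)** *For small $s>0$ and all sufficiently small real or imaginary $r$, one has $(g^x)^2+(g^z)^2\le m^2$.*

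For imaginary $r$, quantize along $\hat y$ and let $\mathcal A=\bar N^x_{\rm e}\bar N^x_{\rm o}+\bar N^z_{\rm e}\bar N^z_{\rm o}$. For real $r$, quantize along $\hat x$ and let $\mathcal A=\bar{\mathbf N}_{\rm e}\cdot\bar{\mathbf N}_{\rm o}$. In the second case $g^y$ is imaginary. In both cases (11) gives

$$
\langle\mathcal A\rangle_w\ge(g^x)^2+(g^z)^2-C/R-o(1). \tag{13}
$$

Suppose $|r\varphi|\le su$. After Marshall's transformation, the off-diagonal elements of $-H+\sum w\cdot\mathbf N$ and of $\mathcal A$ are nonnegative. So on a torus $Z[w]$ is a sum over spin histories with nonnegative weights. The off-diagonal part of $\mathcal A$ exchanges two antiparallel spins of the block.

Let $Q$ be a space-time cube with side proportional to $\ell$. Let $Z_\lambda$ be $Z[w]$ with $\lambda\int_Q\mathcal A$ added to the exponent, where the integral runs over translates of the block and $\lambda>0$. Bounding the evolution operator by its norm gives, after $L\to\infty$ and $h\to0$,

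$$
\ln(Z_\lambda/Z_0)\le|Q|\big(\lambda M_R+o(\lambda)\big)+C_R\,\ell^2 . \tag{14}
$$

Here $M_R$ is the largest expectation of $\mathcal A$ in an undoped zero-field ground state. We have used $\int|w|\le C\ell$ and $|\ln Z_0|\le C\ell$.

For the opposite bound we modify histories locally, as in the finite-energy arguments of percolation theory. For each long exchange in $\mathcal A$, fix a shortest path between its two sites. For each spin configuration on that path, fix a sequence of $n\le4R$ nearest-neighbour exchanges of antiparallel spins with the same net effect.

Fix a small $\theta>0$. Call an occurrence of this sequence a *burst* if it starts at a time $\tau$, ends before $\tau+\theta$, and no other jump occurs within distance $10R$ during $[\tau-\theta,\tau+\theta]$. Distinct bursts cannot overlap. Any set of them can therefore be replaced by long exchanges at their starting times. Each replacement changes the diagonal weight by a factor between $e^{-C_R\theta}$ and $e^{C_R\theta}$.

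Integrating over the later jump times gives a burst the weight $W=(J/2)^n\theta^{n-1}/(n-1)!$. Let $\lambda\alpha$ be the amplitude of the corresponding long exchange in $Z_\lambda$, and put $\sigma=e^{-C_R\theta}\alpha/W$. Keeping only the histories produced by these replacements, we obtain

$$
Z_\lambda/Z_0\ge\mathbb E\Big[e^{\lambda\int_Q\mathcal A_{\rm diag}}\prod_{\rm bursts}(1+\lambda\sigma)\Big],
$$

where $\mathbb E$ is the average over histories at $\lambda=0$.

Reversing a single replacement gives

$$
\mathbb E\sum_{\rm bursts}\sigma\ge\int_Q\langle\mathcal A_{\rm off}\rangle_w-C_R\theta|Q| .
$$

Indeed, the only histories lost are those with a second jump nearby. Their weight is at most $C_R\theta$ per insertion, because four-point functions are bounded. Jensen's inequality now yields

$$
\ln(Z_\lambda/Z_0)\ge\lambda\int_Q\langle\mathcal A\rangle_w-|Q|\big(C_R\lambda\theta+C_{R,\theta}\lambda^2\big). \tag{15}
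$$

Combine (13)–(15) and let $\ell\to\infty$, $\lambda\to0$ and $\theta\to0$, in this order. Since $Q$ is arbitrary, $(g^x)^2+(g^z)^2\le M_R+C/R$.

Finally, $\mathcal A\le\bar{\mathbf N}^2$, where $\bar{\mathbf N}$ is the average over the whole block. By convexity, $\bar{\mathbf N}^2$ is at most its mean over smaller blocks, up to boundary terms. A limit of maximizing states thus has $\langle\bar{\mathbf N}^2\rangle\ge\limsup M_R$ for every block size. Its ergodic components are ground states, and by rotation invariance their moments have length at most $m$. Hence $\limsup M_R\le m^2$, and (C) is proved.

We can now determine $K$. At $r=0$, $\ln Z$ is convex in real $s$, as one sees by quantizing along $\hat z$. So $\int ug^z\ge m\int u$ for $s>0$, and (C) forces $g^z=m$ wherever $u>0$.

By symmetry, $g^x$ is odd in $r$ and $g^z$ is even. Since (C) holds for both signs of $r^2$, the $r^2$ term of $(g^x)^2+(g^z)^2$ must vanish. Define the symmetric operator $K_s$ by $K_s\varphi=\partial_rg^x|_{r=0}$. Then at $r=0$

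$$
m\,\partial_r^2g^z=-(K_s\varphi)^2 .
$$

By (B), $K_s$ is bounded in the supremum norm and holomorphic for small $s$. One subsequence therefore serves for all $\varphi$ and for countably many $u$. The operator $K_0$ is the Fourier multiplier $K$ of (8).

The functions $\int\varphi g^x$ and $\int ug^z$ are the $r$- and $s$-derivatives of $\lim\ell^{-1}\ln Z$. Equating mixed derivatives gives $\partial_s(\varphi,K_s\varphi)=-\int u(K_s\varphi)^2/m$. After polarization this reads $\partial_sK_s=-K_suK_s/m$, so

$$
K_s=K^{1/2}\Big(1+\frac sm\,K^{1/2}uK^{1/2}\Big)^{-1}K^{1/2}. \tag{16}
$$

By (8) and Hardy's inequality, $K^{1/2}uK^{1/2}$ is a bounded nonnegative operator on $L^2(\mathbb R^3)$. So the right side of (16), as a form on test functions, is holomorphic for ${\rm Re}\,s>0$.

The source (12) lies in $\mathcal T_{\hat z}$ when ${\rm Re}\,s>C|r|$. By (9) and Harnack's inequality, the approximants of $K_s$ at finite $\ell$ are locally uniformly bounded for ${\rm Re}\,s>0$. Vitali's theorem then extends (16) to all $s>0$. These approximants have nonnegative kernels, and hence so does (16).

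Now let $u\uparrow1$. Monotone convergence of quadratic forms [14] shows that $K/(1+\lambda K)$ has a nonnegative kernel for every $\lambda>0$. The mass of this kernel is finite because the multiplier is bounded. As in the potential theory of convolution semigroups [15], it follows that, with $p=(k,\nu)$ and $\nu\ne0$,

$$
\psi_\lambda(p):=\frac\lambda{1+\lambda K(p)}=\int(1-\cos p\cdot X)\,\Pi_\lambda(dX),\qquad\Pi_\lambda\ge0 .
$$

There is no constant term, because $K(0,\nu)\to\infty$ as $\nu\to0$. The centred fourth difference with step $q$ therefore obeys

$$
|\Delta_q^4\psi_\lambda(p)|\le\int(2-2\cos q\cdot X)^2\,\Pi_\lambda(dX)=8\psi_\lambda(q)-2\psi_\lambda(2q).
$$

Take $q$ along the frequency axis and let $\lambda\to\infty$, so that $\psi_\lambda\to1/K$. The right side tends to zero, because $1/K(0,\nu)=\nu^2/A$. So the fourth differences of $1/K(k,\cdot)$ vanish on every progression that avoids $\nu=0$, including those that straddle it. Thus $1/K$ is an even polynomial in $\nu$ of degree at most three. Since $\mu_k^\infty$ has mass $A$,

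$$
K(k,\nu)=\frac A{\nu^2+\Omega(k)^2},\qquad \mu_k^\infty=\frac A2\big(\delta_{\Omega(k)}+\delta_{-\Omega(k)}\big). \tag{17}
$$

The dispersion follows from (7). Bernstein's inequality gives $2(1-\cos t'\Omega)/t'^2\le4V^2k^2$. Letting $t'\to0$, we see that $\Omega^2$ is bounded by $4V^2k^2$ and has spectrum $\{0\}$. It is therefore a quadratic form, and the symmetry of the square gives $\Omega=v|k|$. We have $v\le2V$, while (5) gives $v^2\ge A/C$.

The two bounds in (5) also prevent the rescaled weight $\mu_k(d\omega)/\omega$ from escaping to zero or infinite frequency. Hence, weakly in $\omega$ and locally uniformly in $k\neq0$,

$$
\ell^{-1}S(k/\ell,d\omega/\ell)\longrightarrow\frac A{2v|k|}\,\delta_{v|k|}(d\omega).
$$

Every sequence $\ell\to\infty$ has such a subsequence, with the same $A$ and with $v$ in a fixed compact subset of $(0,\infty)$. This proves (i) and (ii).

We now add the holes. Their kinetic energy per site is at most $C|t|\delta$ in modulus. Emptying or refilling a fraction $\delta$ of the sites changes the other terms of (1) by at most $C\delta$. Comparison with the Néel state therefore gives

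$$
\langle N^z\rangle_{\delta,h}\ge m-C\delta/h .
$$

Under either hypothesis of (iii), any limit $\varrho$ of the doped states is thus an undoped zero-field ground state with moment $m$. We show that $\varrho$ is the Néel state.

Let $B=\prod_{j=1}^pe^{b_j\cdot\mathbf N_{i_j}}$, with distinct sites and real vectors $b_j$ that have $b_j^x>0$. Work on an undoped torus in a small field $h$, with ground energy $E$, and put $T=h^{-1/2}$. The sum rules at $k=0$ give

$$
\sum_i\sum_{n\in\mathbb Z}G\big(0,(i,nT)\big)\le S(0)+\frac1{hT}\le\frac C{\sqrt h}.
$$

Fix a small $\varepsilon>0$. From a periodic array of disjoint copies of $B$, translated by vectors in $2\mathbb Z^2$, retain each copy with probability $c\varepsilon\sqrt h$. Repeat the retained copies at all times $nT$. Discard any copy for which the sum in (A), due to all the other insertions, exceeds $\varepsilon$. Markov's inequality and $G\ge0$ show that some choice leaves $\mathcal N\ge c\varepsilon\sqrt h\,L^2$ copies $B_l$, each with sum at most $\varepsilon$.

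For $0<s<1$ let $e^Y=\prod_l(1-s+sB_l)$. Expand ${\rm Tr}(e^Ye^{-TH})^n$ in the $B_l$, and remove them one at a time using (A). At fixed $L$, the thermal sums in (A) approach their ground-state values as $n\to\infty$. For large $n$ we get

$$
{\rm Tr}(e^Ye^{-TH})^n\le\big(1-s+s\langle B\rangle_h+Cs\varepsilon\big)^{n\mathcal N}\,{\rm Tr}\,e^{-nTH}.
$$

By Segal's inequality [16], $\|e^{Y-TH}\|\le\|e^{Y/2}e^{-TH}e^{Y/2}\|$. Hence

$$
Y-T(H-E)\le\mathcal N\ln\big(1-s+s\langle B\rangle_h+Cs\varepsilon\big). \tag{18}
$$

Evaluate (18) in $\varrho$. Because $\varrho$ has minimal zero-field energy and moment $m$, we have $\varrho(H-E)=L^2o(h)+O(L)$. Divide by $\mathcal N$, and let $L\to\infty$, $h\to0$ and $\varepsilon\to0$. Differentiating at $s=0$ gives $\varrho(B)\le\langle B\rangle$. By continuity this holds whenever all $b_j^x\ge0$. In the same way it holds whenever all $b_j^y\ge0$.

Suppose that $D=\langle\cdot\rangle-\varrho$ vanishes on operators with fewer than $p$ sites. Then the multilinear form $D(\prod_jb_j\cdot\mathbf N_{i_j})$ is nonnegative when all $b_j$ lie in one of these two half-spaces. Reversing $b_1$ shows that the form vanishes if $b_1^x=0$ or $b_1^y=0$. Such vectors span $\mathbb R^3$, so it vanishes identically. By induction, $\varrho=\langle\cdot\rangle$.

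By the Lieb-Robinson bound, $N_j^x(t')$ is approximated in norm by its evolution in a finite box, uniformly for small $h$. The probability of finding a hole in that box tends to zero. Without holes, the dynamics in the box is that of the Heisenberg model. So the correlation functions (2) converge, and Lévy's continuity theorem gives (iii).

In summary, near $(\pi,\pi)$ the transverse spin correlation function of the spin-1/2 Néel state takes the form $(A/2\omega_k)\,\delta(\omega-\omega_k)$, with $\omega_k$ of order $|k|$. The lightly doped $t$-$J$ model inherits this line in the sense of (iii). Independent particle-hole pairs of electrons or spinons cannot produce it. By Wick's theorem their total weight is bounded uniformly in $k$, however well the Fermi surface is nested, whereas the weight of the line diverges as $1/|k|$. At low doping and long wavelength, this establishes in the infinite system the spin-wave interpretation of Ref. [2].

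Three questions remain open. We have shown that $v(k)$ is bounded, asymptotically isotropic and slowly varying, but not that it has a limit. We take $\delta\to0$ before $k\to0$ and obtain no rate, so the spectrum exactly at $(\pi,\pi)$ at fixed doping is not covered. Finally, for doped states with $h$ exactly zero, the condition $\langle N^z\rangle\to m$ in (iii) is a hypothesis that we have not proved.

---

[1] M. Le Tacon *et al.*, Nature Phys. **7**, 725 (2011).

[2] R. Eder and Y. Ohta, *Spin dynamics of the doped t-J model*, arXiv:cond-mat/9408057.

[3] P. Horsch and W. von der Linden, Z. Phys. B **72**, 181 (1988).

[4] T. Koma and H. Tasaki, Commun. Math. Phys. **158**, 191 (1993); J. Stat. Phys. **76**, 745 (1994).

[5] S. Stringari, arXiv:cond-mat/9311020; T. Momoi, arXiv:cond-mat/9406077.

[6] T. Koma, *Dispersion relations of Nambu-Goldstone modes*, arXiv:2105.04970.

[7] P. W. Anderson, Phys. Rev. **86**, 694 (1952); B. I. Halperin and P. C. Hohenberg, Phys. Rev. **188**, 898 (1969).

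[8] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241. Their bound on the limit of $L^{-4}\langle(\sum_i(-1)^iS_i^x)^2\rangle$ in the torus ground state is $7.63\times10^{-4}$ from below.

[9] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).

[10] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988). The transverse static susceptibility at momentum $q$ is at most $C/(2+\cos q_x+\cos q_y)$.

[11] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971). For classical vector spins see F. Dunlop and C. M. Newman, Commun. Math. Phys. **44**, 223 (1975).

[12] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu, and B. Wong, arXiv:2607.14401.

[13] A. Mishra and A. Senthilkumar, arXiv:2612.23527, Lemma 2.3.

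[14] B. Simon, J. Funct. Anal. **28**, 377 (1978).

[15] C. Berg and G. Forst, *Potential Theory on Locally Compact Abelian Groups* (Springer, 1975).

[16] R. Bhatia, *Matrix Analysis* (Springer, 1997), Chap. IX.
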